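\documentclass[12pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Spinorial inner variations and positive curvature]{Spinorial inner variations and stable Ginzburg--Landau solutions under positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Positive curvature forbids nonconstant stable solutions of scalar semilinear equations. We determine the dimensions in which it does the same for the complex Ginzburg--Landau equation on a sphere. On a two-sphere with any metric of nonnegative curvature, and for every value of the parameter $\e$, all stable solutions are constant. The same holds on every hyperk\"ahler K3 surface. In contrast, every sphere of dimension at least three has a metric of positive sectional curvature that supports nonconstant local minimizers. The instability results come from an exact formula for the second variation along spinor-valued inner variations, whose discrepancy term we cancel by solving a Dirac system of positive index.
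\end{abstract}

\section{Introduction and Main Results}

Let $M$ be a compact connected Riemannian manifold, possibly with boundary, and let $k\geq 2$. For $\e>0$, the Ginzburg--Landau functional of a map $u:M\to\R^k$ is
\begin{equation}\label{GL}
E_\e(u)=\int_M \frac{|\nabla u|^2}{2}+\frac{(1-|u|^2)^2}{4\e^2}.
\end{equation}
Its critical points solve $\e^2\Delta u=-(1-|u|^2)u$, with the Neumann condition on $\partial M$. For $k=2$ this is the complex Ginzburg--Landau equation. A solution is \emph{stable} if the second variation is nonnegative. Constants of modulus one are stable. Any other stable solution describes a permanent current or a trapped configuration of vortices, and one would like to know which geometries allow them.

For scalar equations there is a classical answer. Casten and Holland \cite{CH} and Matano \cite{Ma} proved that stable solutions in a convex domain are constant. Jimbo \cite{Ji} proved the same on manifolds of nonnegative Ricci curvature. This leads to the following question.
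\begin{quote}
\emph{Does positive curvature force the stable solutions of the complex Ginzburg--Landau equation to be constant?}
\end{quote}
The scalar proof uses $|\nabla u|$ as a test function and does not apply to systems. The known results for \eqref{GL} are of two kinds.

Results of the first kind rely on symmetries. Jimbo and Morita \cite{JM} treated convex Euclidean domains by means of translations. Cheng \cite{Cheng} treated round spheres and the standard complex projective spaces by the averaging method of Lawson and Simons \cite{LS}. The recent classifications of stable entire solutions in the plane \cite{Planar}, and in the gauged model on $\R^4$ \cite{Ba}, also concern a flat background. Results of the second kind are asymptotic. Serfaty \cite{Se} and Chen \cite{Chen} proved instability of vortices in simply connected planar domains and on surfaces as $\e\to0$, for solutions of energy $O(|\log\e|)$. To our knowledge the question was open even for a triaxial ellipsoid in $\R^3$.

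In this paper we answer the question for spheres of every dimension. The answer is yes in dimension two, for all metrics of nonnegative curvature and all $\e$. It is no in every higher dimension. We also obtain a positive answer on K3 surfaces, which have no continuous symmetries.

Our starting point is the work of Le \cite{Le} on second inner variations, that is, on second derivatives of the energy under deformations of the domain. Le showed that the second inner variation of the Allen--Cahn functional converges to that of the area plus a nonnegative \emph{discrepancy}, which is the cost of stretching the transition layer. He then chose vector fields for which the discrepancy vanishes, and so obtained lower bounds for the Morse index. See \cite{Le2,Ga,MK} for extensions. Such a choice needs a limit interface, and it works only as $\e\to0$. We remove the discrepancy at fixed $\e$, with no information on the shape of the solution. To do so we add a correction to the inner variation, and we let the vector field and the correction solve a first order elliptic system together.

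We first fix the notation. The proofs allow more general potentials. Let $h:\R^k\to\R$ be smooth, with
\begin{equation}\label{hyp}
D^2h \text{ negative definite everywhere},\qquad h>0\text{ somewhere},
\end{equation}
and set $E(u)=\frac12\int_M|\nabla u|^2+h(u)^2$. The functional \eqref{GL} corresponds to $h(u)=(1-|u|^2)/(\sqrt2\,\e)$. A \emph{solution} is a smooth critical point of $E$. A \emph{vacuum} is a constant map with $h(u)=0$. For a solution $u$ we write
\[
H=h(u),\qquad h_a=\partial_ah(u),\qquad A_{ab}=-\partial_a\partial_bh(u),
\]
and we sum over repeated indices $a,b\in\{1,\dots,k\}$. With $\nu$ the outer unit normal, the equation is
\begin{equation}\label{EL}
\Delta u^a=Hh_a\quad\text{in }M,\qquad \partial_\nu u=0\quad\text{on }\partial M,
\end{equation}
and the second variation is
\begin{equation}\label{Q}
Q(v)=\int_M|\nabla v|^2+|h_av^a|^2-HA_{ab}\ip{v^a}{v^b}.
\end{equation}
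The \emph{Morse index} $\ind(u)$ is the largest dimension of a subspace of $H^1(M;\R^k)$ on which $Q$ is negative definite.

Next, let $S=S^+\oplus S^-$ be a graded Dirac bundle over $M$ \cite[\S II.5]{LM}, regarded as a real bundle with a real inner product. Its Clifford multiplication $c(X)$ is parallel and skew-adjoint, exchanges $S^+$ and $S^-$, and satisfies $c(X)^2=-|X|^2$. The Dirac operator $D=\sum_ic(e_i)\nabla_{e_i}$ obeys the Weitzenb\"ock formula
\[
D^2=\nabla^*\nabla+\cR,\qquad \cR=\tfrac12\sum_{i,j}c(e_i)c(e_j)R^S(e_i,e_j).
\]
We work in one of two settings.
\begin{itemize}
\item[(a)] $M$ is closed, and $S^+$ has a global parallel orthonormal frame.
\item[(b)] $M$ is an oriented surface, $S^+=\Lambda^0\oplus\Lambda^2$, $S^-=\Lambda^1$, $c(X)=X^\flat\wedge{}-\iota_X$ and $D=d+d^*$. Then $(1,\mathrm{vol})$ is a parallel frame of $S^+$, and $\cR$ acts on $S^-$ as the Gauss curvature $K$. If $\partial M\neq\emptyset$, all sections $\omega$ are required to satisfy $\iota_\nu\omega=0$ on $\partial M$. We write $\kappa$ for the geodesic curvature of $\partial M$, so that $\kappa=1$ for the unit disc.
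\end{itemize}
If $\phi=(\phi^1,\dots,\phi^k)$ is a $k$-tuple of sections of $S^+$, we define $Q(\phi)$ by \eqref{Q}. In the parallel frame, $\phi$ is a finite list of maps $M\to\R^k$, and $Q(\phi)$ is the sum of their second variations. For a section $\lambda$ of $S^-$ we set
\begin{equation}\label{cD}
\cD(\phi,\lambda)=\Big((D\phi^a+h_a\lambda)_{a=1}^k,\ D\lambda-h_a\phi^a\Big).
\end{equation}

Our first result is the formula on which the instability theorem rests.

\begin{theorem}\label{formula}
In setting \textup{(a)} or \textup{(b)}, let $u$ be a solution that is not a vacuum. Then $H>0$ on $M$. Let $\phi^1,\dots,\phi^k$ be smooth sections of $S^+$, let $s$ be a smooth section of $S^-$, and put $\eta^a=\phi^a-c(\nabla u^a)s$. Then
\begin{equation}\label{main}
\begin{split}
Q(\phi)={}&\int_M|\cD(\phi,Hs)|^2-\int_MHA_{ab}\ip{\eta^a}{\eta^b}\\
&-\int_MH^2\big(|\nabla s|^2+\ip{\cR s}{s}\big)-\int_{\partial M}\kappa H^2|s|^2 .
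\end{split}
\end{equation}
\end{theorem}

\begin{remark}
Let $M$ be closed and $\eta=0$. Then \eqref{main} reads
\begin{equation}\label{inner}
Q(\phi)=\int_M\sum_a\Big|\sum_ic(e_i)c(\nabla u^a)\nabla_{e_i}s\Big|^2+H^2|Ds|^2-H^2\big(|\nabla s|^2+\ip{\cR s}{s}\big).
\end{equation}
On a surface, the two components of $\phi$ are, up to sign, the derivatives of $u$ along the vector field $X=s^\sharp$ and along its rotation by a right angle. Thus \eqref{inner} is the sum of two second inner variations. The first term vanishes when $X$ is conformal. The term $H^2|Ds|^2$ remains, and it contains the cost of dilating the vortex cores. It is the counterpart of the discrepancy in \cite{Le}. The correction $\eta$ allows us to cancel both positive terms, and it enters the rest of \eqref{main} with the favorable sign.
\end{remark}

\begin{remark}
The operator \eqref{cD} has the form of the fermionic operator in a supersymmetric model of Wess--Zumino type \cite{WZ}, and $(c(\nabla u)s,Hs)$ is the supersymmetry transform of $u$. The idea of producing destabilizing variations from an index theorem goes back to work on harmonic spheres and Yang--Mills fields; see \cite{MM,Ta,MW}. We have not found \eqref{main} in the literature.
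\end{remark}

The operator $\cD$ contains $k$ copies of the Dirac operator on $S^+$ and only one copy on $S^-$. Its Fredholm index is therefore positive in the following cases.

\begin{theorem}\label{Morse}
Assume \eqref{hyp}, and let $u$ be a solution that is not a vacuum.
\begin{itemize}
\item[(i)] Let $M$ be a two-sphere or a disc, with $K\geq0$ and $\kappa\geq0$. Then
\[
\ind(u)\geq\tfrac12(k-1)\chi(M).
\]
\item[(ii)] Let $M$ be a K3 surface with a hyperk\"ahler metric. Then $\ind(u)\geq k-1$.
\end{itemize}
In particular, on these manifolds and for every $\e>0$, the only stable critical points of \eqref{GL} are the constants of modulus one.
\end{theorem}

No bound on the energy and no symmetry is assumed. Part (i) covers every smooth closed convex surface in $\R^3$.

\begin{remark}
On a closed manifold, the critical point $u\equiv0$ of \eqref{GL} has index $k$ when $\e$ is large. So the bound $k-1$ cannot be raised by more than one. The hypothesis on the topology cannot be dropped: on a flat torus, a nonconstant plane wave $\sqrt{1-\e^2|\xi|^2}\,e^{i\xi\cdot x}$ is stable when $\e$ is small.
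\end{remark}

\begin{remark}
Part (ii) is not explained by a lack of stable minimal surfaces. On an elliptic K3 surface, two smooth fibers with opposite orientations form a stable minimal surface that is homologous to zero. The closest statement for the area functional is due to Micallef and Wolfson \cite{MW}. They proved that a stable minimal surface in a hyperk\"ahler four-manifold is holomorphic if its normal bundle has a nonzero holomorphic section.
\end{remark}

Our last result shows that Theorem \ref{Morse}(i) has no analogue in higher dimensions.

\begin{theorem}\label{example}
Let $k=2$ and $n\geq3$. There is a metric of positive sectional curvature on $\Sph^n$ for which $E_\e$ has a nonconstant local minimizer, for all sufficiently small $\e$.
\end{theorem}

Thus positive curvature on $\Sph^n$, $n\ge2$, forces the stable solutions of the complex equation to be constant if and only if $n=2$.

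\begin{remark}
The metrics in Theorem \ref{example} are Cheeger deformations \cite{Cheeger} of the round metric. For $n=3$ they are Berger metrics, which are known to admit stable minimal submanifolds \cite{TU}. The local minimizers are found by the method of Kohn and Sternberg \cite{KS}, which was applied to vortex lines in \cite{MSZ}. Our metrics are strongly collapsed. We do not decide whether quarter pinching excludes nonconstant stable solutions when $n\geq3$.
\end{remark}

\section{Proof of the Main Results}

We prove Theorems \ref{formula}, \ref{Morse} and \ref{example} in this order.

\begin{proof}[Proof of Theorem \ref{formula}]
We begin with the positivity of $H$. By \eqref{EL} and the chain rule,
\begin{equation}\label{Heq}
-\Delta H+h_ah_aH=A_{ab}\ip{\nabla u^a}{\nabla u^b}\geq0\quad\text{in }M,\qquad\partial_\nu H=0\quad\text{on }\partial M .
\end{equation}
Suppose that $\min H\leq0$. By the strong maximum principle and Hopf's lemma, $H$ is constant. Then \eqref{Heq} gives $\nabla u=0$ and $h_ah_aH=0$. By \eqref{hyp}, a critical point of $h$ is a maximum point, and $h$ is positive there. Hence $H=0$ and $u$ is a vacuum, contrary to the assumption. So $H>0$.

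Next we record three integral formulas. For sections $\omega,\omega'$ of $S$, $\psi$ of $S^+$ and $\lambda$ of $S^-$,
\begin{align}
\int_M\ip{D\omega}{\omega'}&=\int_M\ip{\omega}{D\omega'},\label{sym}\\
\int_M|D\psi|^2&=\int_M|\nabla\psi|^2,\label{plus}\\
\int_M|D\lambda|^2&=\int_M|\nabla\lambda|^2+\ip{\cR\lambda}{\lambda}+\int_{\partial M}\kappa|\lambda|^2 .\label{minus}
\end{align}
In setting (a), these follow from the symmetry of $D$ and the Weitzenb\"ock formula, since $\cR=0$ on the flat bundle $S^+$.

In setting (b), the boundary term in \eqref{sym} is the integral of $\ip{\omega}{\iota_\nu\omega'}-\ip{\iota_\nu\omega}{\omega'}$, which is zero. For \eqref{plus}, write $\psi=f+g\,\mathrm{vol}$, where $g=0$ on $\partial M$. Then $D\psi=df-*dg$, and the mixed term in $\int|D\psi|^2$ is $2\int df\wedge dg=2\int_{\partial M}f\,dg=0$. For \eqref{minus}, let $X=\lambda^\sharp$, which is tangent to $\partial M$. We have
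\begin{align*}
|D\lambda|^2&=(\dv X)^2+|\nabla X|^2-\tr\big((\nabla X)^2\big)\\
&=|\nabla X|^2+K|X|^2+\dv\big(X\dv X-\nabla_XX\big),
\end{align*}
and $\ip{X\dv X-\nabla_XX}{\nu}=\kappa|X|^2$ on $\partial M$. This proves \eqref{minus}.

Now put $\lambda=Hs$ and expand the square:
\[
\int_M|\cD(\phi,\lambda)|^2=I_1+I_2+I_3,
\]
where
\begin{align*}
I_1&=\int_M\sum_a|D\phi^a|^2+|h_a\phi^a|^2,\\
I_2&=2\int_M\ip{h_aD\phi^a}{\lambda}-\ip{D\lambda}{h_a\phi^a},\\
I_3&=\int_M|D\lambda|^2+h_ah_a|\lambda|^2 .
\end{align*}
By \eqref{plus} and \eqref{Q},
\begin{equation}\label{I1}
I_1=Q(\phi)+\int_MHA_{ab}\ip{\phi^a}{\phi^b}.
\end{equation}
The Leibniz rule gives $D(h_a\phi^a)=h_aD\phi^a-A_{ab}\,c(\nabla u^b)\phi^a$. Using \eqref{sym} and the skew-adjointness of $c$, we get
\begin{equation}\label{I2}
I_2=2\int_MA_{ab}\ip{\lambda}{c(\nabla u^b)\phi^a}=-2\int_MHA_{ab}\ip{\phi^a}{c(\nabla u^b)s}.
\end{equation}
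Since $\partial_\nu H=0$,
\[
\int_M|\nabla\lambda|^2=\int_MH^2|\nabla s|^2+\ip{\nabla H}{\nabla(H|s|^2)}=\int_MH^2|\nabla s|^2-H\Delta H\,|s|^2 .
\]
Together with \eqref{minus} and \eqref{Heq}, this yields
\begin{equation}\label{I3}
I_3=\int_MHA_{ab}\ip{\nabla u^a}{\nabla u^b}|s|^2+H^2\big(|\nabla s|^2+\ip{\cR s}{s}\big)+\int_{\partial M}\kappa H^2|s|^2 .
\end{equation}
Finally, polarizing $|c(X)s|^2=|X|^2|s|^2$ gives
\[
\ip{\nabla u^a}{\nabla u^b}|s|^2=\ip{c(\nabla u^a)s}{c(\nabla u^b)s}.
\]
As $A$ is symmetric, the three terms of \eqref{I1}, \eqref{I2} and \eqref{I3} that contain $A$ add up to $\int_MHA_{ab}\ip{\eta^a}{\eta^b}$. This proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Morse}]
In case (i) we use setting (b). In case (ii) the holonomy group is $SU(2)$. Hence $M$ is spin, one half-spinor bundle is trivialized by parallel sections, and the other has no nonzero parallel section \cite[\S IV.9]{LM}. We call the first $S^+$ and the second $S^-$, and use setting (a). Here $\cR=0$, because the scalar curvature vanishes.

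Let $r$ be the real rank of $S^+$, so that $r=2$ in case (i) and $r=4$ in case (ii). Let $D^\pm$ be the restriction of $D$ to the $H^1$ sections of $S^\pm$, with the boundary condition of setting (b) if $\partial M\neq\emptyset$. These operators are elliptic, Fredholm into $L^2$, and adjoint to each other. For the case with boundary, where $\iota_\nu\omega=0$ is the absolute boundary condition, see \cite{Gi}. Let $m$ be the real Fredholm index of $D^+$. In case (i), Hodge theory gives $m=\chi(M)$. In case (ii), harmonic spinors are parallel, so $m=4$.

We use two claims.

\begin{claim}[existence]\label{exist}
The kernel of $\cD$ consists of smooth sections and has dimension at least $(k-1)m$.
\end{claim}

\begin{claim}[negativity]\label{neg}
If $(\phi,\lambda)$ is a nonzero element of $\ker\cD$, then $Q(\phi)<0$.
\end{claim}

Assume these claims for the moment. By Claim \ref{neg}, the map $(\phi,\lambda)\mapsto\phi$ is injective on $\ker\cD$, and $Q$ is negative definite on its image. In the parallel frame of $S^+$, this image is a subspace of $H^1(M;\R^k)^r$, and $Q$ is the direct sum of $r$ copies of \eqref{Q}. By the spectral theorem, this direct sum has index $r\ind(u)$. Claim \ref{exist} now gives
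\[
r\ind(u)\geq(k-1)m,
\]
which is the assertion in both cases.

\emph{Proof of Claim \ref{exist}.} By \eqref{cD}, the operator $\cD$ is the direct sum of $k$ copies of $D^+$ and one copy of $D^-$, plus a term of order zero with smooth coefficients. That term is compact from $H^1$ to $L^2$. Hence $\cD$ is Fredholm of index $km-m$, and its kernel has at least this dimension. Smoothness follows from elliptic regularity.

\emph{Proof of Claim \ref{neg}.} Since $H>0$, we may write $\lambda=Hs$ with $s$ smooth. In case (i), $s$ satisfies the same boundary condition as $\lambda$. Because $\cD(\phi,Hs)=0$, $\cR\geq0$ on $S^-$ and $\kappa\geq0$, formula \eqref{main} gives
\[
Q(\phi)\leq-\int_MHA_{ab}\ip{\eta^a}{\eta^b}-\int_MH^2|\nabla s|^2 .
\]
Suppose that $Q(\phi)\geq0$. Then $\eta=0$ and $s$ is parallel. In case (ii) it follows that $s=0$. In case (i), a nonzero parallel $s$ would give a nowhere vanishing vector field tangent to $\partial M$. This is impossible because $\chi(M)\neq0$. So $s=0$ in both cases. Then $\lambda=0$ and $\phi^a=\eta^a+c(\nabla u^a)s=0$, a contradiction.
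\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
We use the following compactness theorem of Jerrard and Soner \cite{JS} and of Alberti, Baldo and Orlandi \cite{ABO}. It is local in nature; see \cite{DP} for its form on manifolds. Let $u_\e=(u^1_\e,u^2_\e)$ be maps on a closed oriented Riemannian $n$-manifold, defined for a sequence $\e\to0$, with $E_\e(u_\e)\leq C|\log\e|$. Then there is an integral $(n-2)$-cycle $\Gamma$ such that, along a subsequence,
\begin{equation}\label{compact}
\frac1\pi\int du_\e^1\wedge du_\e^2\wedge\beta\to\Gamma(\beta),\qquad
\pi\,\mathbf M(\Gamma)\leq\liminf\frac{E_\e(u_\e)}{|\log\e|}.
\end{equation}
Here $\beta$ is any smooth $(n-2)$-form and $\mathbf M$ denotes the mass.

\emph{The metric.} Regard $\Sph^n$ as the unit sphere of $\mathbb C^2\times\R^{n-3}$, with coordinates $(z_1,z_2,x)$ and round metric $g$. The circle acts by
\[
e^{i\theta}\cdot(z_1,z_2,x)=(e^{i\theta}z_1,e^{i\theta}z_2,x).
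\]
Its generator $V$ satisfies $|V|_g^2=|z_1|^2+|z_2|^2$. For $t>0$, define the metric $g_t$ by its norm on covectors,
\begin{equation}\label{gt}
|\alpha|_{g_t}^2=|\alpha|_g^2+t\,\alpha(V)^2 .
\end{equation}
Its volume element is $(1+t|V|_g^2)^{-1/2}$ times that of $g$.

Give $\Sph^n\times\Sph^1$ the product metric $g+t^{-1}d\theta^2$. By \eqref{gt}, the map $(y,e^{i\theta})\mapsto e^{i\theta}\cdot y$ is a Riemannian submersion onto $(\Sph^n,g_t)$. At $\theta=0$, its horizontal vectors are those of the form $(\alpha^\sharp,t\alpha(V)\partial_\theta)$, where $\sharp$ refers to $g$. So every horizontal plane there projects injectively to the first factor, and has positive curvature in the product. By O'Neill's formula, $g_t$ has positive sectional curvature.

\emph{A comparison map.} Let $v_\e=z_1/\max\{|z_1|,\e\}$. On $\{|z_1|>\e\}$ we have $|v_\e|=1$ and $|dv_\e|^2_{g_t}=|z_1|^{-2}+t$. The set $\{|z_1|\leq\e\}$ contributes $O(1)$ to the energy. Integrating in polar coordinates around the sphere $\Gamma_0=\{z_1=0\}$, we find for fixed $t$
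\begin{equation}\label{upper}
E_\e(v_\e)=\pi m_t|\log\e|+O(1),\qquad m_t=\int_{\Gamma_0}(1+t|z_2|^2)^{-1/2}\,d\mathrm{vol}_g .
\end{equation}
Since $n\geq3$, we have $z_2\neq0$ almost everywhere on $\Gamma_0$. Hence $m_t\to0$ as $t\to\infty$.

\emph{The mean winding number.} Choose a closed $(n-1)$-dimensional disc $B$ in the open hemisphere $\{z_1\in(0,\infty)\}$. The map $(y,e^{i\theta})\mapsto e^{i\theta}\cdot y$ embeds $B\times\Sph^1$ in $\Sph^n$. Let $f:B\to\Sph^{n-1}$ be a smooth map of degree one that is constant near $\partial B$. Define $F:\Sph^n\to\Sph^{n-1}$ by $F(e^{i\theta}\cdot y)=f(y)$ for $y\in B$, and extend it by that constant. Then $F$ is smooth and $dF(V)=0$. By \eqref{gt}, its Lipschitz constant $L$ with respect to $g_t$ does not depend on $t$.

Let $\Omega$ be the volume form of $\Sph^{n-1}$, normalized to have integral one. The form $F^*\Omega$ is closed, so $F^*\Omega=d\beta$ for a smooth $(n-2)$-form $\beta$. For $u\in H^1(\Sph^n;\R^2)$, set
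\begin{equation}\label{I}
I(u)=\frac1{2\pi}\int_{\Sph^n}(u^1du^2-u^2du^1)\wedge F^*\Omega=\frac1\pi\int_{\Sph^n}du^1\wedge du^2\wedge\beta .
\end{equation}
The first expression shows that $I$ is sequentially continuous for the weak topology of $H^1$, and that it vanishes on constants. For small $\e$ we have $v_\e(e^{i\theta}\cdot y)=e^{i\theta}$ for all $y\in B$. We orient $\Sph^n$ so that $I(v_\e)=1$.

\begin{claim}[quantization]\label{quant}
If $t$ is large, no integral $(n-2)$-cycle $\Gamma$ in $(\Sph^n,g_t)$ satisfies both $\mathbf M(\Gamma)\leq m_t$ and $\Gamma(\beta)=\frac12$.
\end{claim}

Fix $t$ as in the claim. By the direct method, $E_\e$ has a minimizer $u_\e$ in the class
\[
\{u\in H^1\cap L^4: I(u)\geq\tfrac12\}.
\]
This class contains $v_\e$ for small $\e$, so $E_\e(u_\e)\leq\pi m_t|\log\e|+O(1)$ by \eqref{upper}. Suppose that $I(u_\e)=\frac12$ along a sequence $\e\to0$. Then \eqref{compact} and \eqref{I} produce an integral cycle with $\mathbf M(\Gamma)\leq m_t$ and $\Gamma(\beta)=\frac12$. This contradicts Claim \ref{quant}.

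Hence $I(u_\e)>\frac12$ for all small $\e$. This is an open condition in $H^1$, so $u_\e$ is a local minimizer of $E_\e$. It is not constant, since $I(u_\e)\neq0$. Testing its equation with $(|u_\e|-1)_+u_\e/|u_\e|$ gives $|u_\e|\leq1$, and elliptic regularity shows that $u_\e$ is smooth. It is therefore a nonconstant stable solution.

\emph{Proof of Claim \ref{quant}.} Let $\Gamma$ be an integral $(n-2)$-cycle with $\mathbf M(\Gamma)\leq m_t$. Since $H_{n-2}(\Sph^n;\mathbb Z)=0$, we can write $\Gamma=\partial N$ for an integral current $N$. The push-forward $F_\#N$ is an integral current of top dimension in $\Sph^{n-1}$. It is therefore given by an integer-valued function $q$ of bounded variation \cite[4.5.17]{Fe}, and
\[
\int_{\Sph^{n-1}}|Dq|=\mathbf M(F_\#\Gamma)\leq L^{n-2}m_t .
\]
Moreover, $\Gamma(\beta)=N(F^*\Omega)=\int q\,\Omega$ is the mean value $\bar q$ of $q$. As $q$ takes integer values, the Poincar\'e inequality on $\Sph^{n-1}$ gives
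\[
\operatorname{dist}\big(\Gamma(\beta),\mathbb Z\big)\leq\int_{\Sph^{n-1}}|q-\bar q|\,\Omega\leq C_nL^{n-2}m_t .
\]
For large $t$ the right-hand side is less than $\frac12$. This proves the claim and the theorem.
\end{proof}

\begin{thebibliography}{99}
{\small
\bibitem{ABO} Alberti, G.; Baldo, S.; Orlandi, G. Variational convergence for functionals of Ginzburg--Landau type. {\it Indiana Univ. Math. J.} {\bf 54} (2005), 1411--1472.
\bibitem{Ba} Badran, M. Stable solutions in the abelian Higgs model. arXiv:2609.11647.
\bibitem{CH} Casten, R. G.; Holland, C. J. Instability results for reaction diffusion equations with Neumann boundary conditions. {\it J. Differential Equations} {\bf 27} (1978), 266--273.
\bibitem{Cheeger} Cheeger, J. Some examples of manifolds of nonnegative curvature. {\it J. Differential Geom.} {\bf 8} (1973), 623--628.
\bibitem{Chen} Chen, K.-S. Instability of Ginzburg--Landau vortices on manifolds. {\it Proc. Roy. Soc. Edinburgh Sect. A} {\bf 143} (2013), 337--350.
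\bibitem{Cheng} Cheng, D. R. Instability of solutions to the Ginzburg--Landau equation on $S^n$ and $\mathbb{CP}^n$. {\it J. Funct. Anal.} {\bf 279} (2020), 108669.
\bibitem{DP} De Philippis, G.; Pigati, A. Non-degenerate minimal submanifolds as energy concentration sets: a variational approach. arXiv:2205.12389.
\bibitem{Fe} Federer, H. {\it Geometric measure theory.} Springer, 1969.
\bibitem{Ga} Gaspar, P. The second inner variation of energy and the Morse index of limit interfaces. {\it J. Geom. Anal.} {\bf 30} (2020), 69--85.
\bibitem{Gi} Gilkey, P. B. {\it Invariance theory, the heat equation, and the Atiyah--Singer index theorem.} Second edition, CRC Press, 1995.
\bibitem{JS} Jerrard, R. L.; Soner, H. M. The Jacobian and the Ginzburg--Landau energy. {\it Calc. Var. Partial Differential Equations} {\bf 14} (2002), 151--191.
\bibitem{Ji} Jimbo, S. On a semilinear diffusion equation on a Riemannian manifold and its stable equilibrium solutions. {\it Proc. Japan Acad. Ser. A} {\bf 60} (1984), 349--352.
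\bibitem{JM} Jimbo, S.; Morita, Y. Stability of nonconstant steady-state solutions to a Ginzburg--Landau equation in higher space dimensions. {\it Nonlinear Anal.} {\bf 22} (1994), 753--770.
\bibitem{KS} Kohn, R. V.; Sternberg, P. Local minimisers and singular perturbations. {\it Proc. Roy. Soc. Edinburgh Sect. A} {\bf 111} (1989), 69--84.
\bibitem{LM} Lawson, H. B.; Michelsohn, M.-L. {\it Spin geometry.} Princeton University Press, 1989.
\bibitem{LS} Lawson, H. B.; Simons, J. On stable currents and their application to global problems in real and complex geometry. {\it Ann. of Math.} {\bf 98} (1973), 427--450.
\bibitem{Le} Le, N. Q. On the second inner variation of the Allen--Cahn functional and its applications. {\it Indiana Univ. Math. J.} {\bf 60} (2011), 1843--1856.
\bibitem{Le2} Le, N. Q. On the second inner variations of Allen--Cahn type energies and applications to local minimizers. arXiv:1408.6481.
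\bibitem{MK} Marx-Kuo, J. Second inner variations of energy and index of codimension $2$ minimal submanifolds. arXiv:2307.09733.
\bibitem{Ma} Matano, H. Asymptotic behavior and stability of solutions of semilinear diffusion equations. {\it Publ. Res. Inst. Math. Sci.} {\bf 15} (1979), 401--454.
\bibitem{MM} Micallef, M. J.; Moore, J. D. Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes. {\it Ann. of Math.} {\bf 127} (1988), 199--227.
\bibitem{MW} Micallef, M. J.; Wolfson, J. G. The second variation of area of minimal surfaces in four-manifolds. {\it Math. Ann.} {\bf 295} (1993), 245--267.
\bibitem{MSZ} Montero, J. A.; Sternberg, P.; Ziemer, W. P. Local minimizers with vortices in the Ginzburg--Landau system in three dimensions. {\it Comm. Pure Appl. Math.} {\bf 57} (2004), 99--125.
\bibitem{Se} Serfaty, S. Stability in 2D Ginzburg--Landau passes to the limit. {\it Indiana Univ. Math. J.} {\bf 54} (2005), 199--221.
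\bibitem{Planar} Stable solutions of the Ginzburg--Landau equation. Preprint, arXiv:2612.09577.
\bibitem{Ta} Taubes, C. H. Stability in Yang--Mills theories. {\it Comm. Math. Phys.} {\bf 91} (1983), 235--263.
\bibitem{TU} Torralbo, F.; Urbano, F. Index of compact minimal submanifolds of the Berger spheres. {\it Calc. Var. Partial Differential Equations} {\bf 61} (2022).
\bibitem{WZ} Wess, J.; Zumino, B. A Lagrangian model invariant under supergauge transformations. {\it Phys. Lett. B} {\bf 49} (1974), 52--54.
}
\end{thebibliography}

\end{document}
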